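# Large cells of hyperbolic Poisson hyperplane tessellations are Brownian trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kendall's conjecture, a theorem in Euclidean space, says that large cells of an isotropic Poisson hyperplane tessellation are nearly round. We solve Kendall's problem in the hyperbolic plane at every intensity for which the cells are bounded. A cell conditioned on large area $V$ and rescaled by $V^{-1/2}$ converges to the Brownian continuum random tree. The same holds in every dimension for an open interval of intensities containing the critical one. We also obtain sharp volume tails and the critical behaviour with explicit constants, and show that the intensity of bounded cells has a third-order phase transition.

## 1. Introduction

Let $d\ge2$. Write $[K]$ for the set of hyperplanes of $\mathbb H^d$ that meet $K$. Let $\mu$ be the invariant measure on hyperplanes, normalized so that $W(K):=\mu([K])$ is the length of $K$ when $K$ is a segment. Consider a Poisson process with intensity $\lambda\mu$; the parameter in [GKT] is $t=\pi\lambda$. Let $Z$ be the cell containing the origin $o$, and let $V=|Z|$ be its volume.

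The intensity $\gamma(\lambda)$ of bounded cells and the typical bounded cell $Z^{\rm typ}$ satisfy, by mass transport,
$$\gamma(\lambda)\,\mathbb E\,g(Z^{\rm typ})=\mathbb E\big[g(Z)/V;\ Z\text{ bounded}\big]\tag{1}$$
for every isometry-invariant $g\ge0$. Put
$$\omega_j=\frac{2\pi^{j/2}}{\Gamma(j/2)},\qquad \lambda_c=d-1,\qquad A=2^{1-d}\omega_d,\qquad \omega=\omega_{d-1}.$$

### Previous results

*The phase transition.* All cells are bounded if and only if $\lambda\ge\lambda_c$. See [PB, BJST] for $d=2$ and [GoKT, BGR] in general. In this regime Gusakova, Kabluchko and Thäle [GKT] proved
$$\gamma(\lambda)=p_d(\lambda):=\frac2{\omega_{d+1}}\sum_{0\le j\le d/2}(-1)^j\frac{(\pi\lambda)^{d-2j}}{(d-2j)!}.\tag{2}$$
They also showed that the critical typical cell has finite mean volume and infinite variance. By Bühler, Hug and Thäle [BHT] and Bühler and Thäle [BT], $\mathbb EV<\infty$ exactly when $\lambda>\lambda_c$, and as $\lambda\downarrow\lambda_c$,
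$$\mathbb EV\sim A(\lambda-\lambda_c)^{-1},\qquad \mathbb EV^2\sim A\omega(\lambda-\lambda_c)^{-3}.\tag{3}$$
For $d=2$, Tykesson and Calka [TC] showed that the critical cell reaches distance $r$ with probability of order $1/r$.

*Large cells.* Kendall's conjecture was proved in $\mathbb R^2$ by Kovalenko [Ko], and in $\mathbb R^d$ by Hug, Reitzner and Schneider [HRS]. In $\mathbb H^d$, Herold [He] proved roundness in a different limit, in which the volume threshold is fixed and $\lambda\to\infty$. The two limits are equivalent only in Euclidean space. To my knowledge, neither the shape of large cells nor the asymptotics of the volume tail was known at any fixed intensity in $\mathbb H^d$.

### New results

Let $\mathcal T$ be Aldous's continuum random tree [A], coded by twice the normalized Brownian excursion and equipped with its mass measure.

**Theorem 1.** For each $d\ge2$ there is $\varepsilon_d>0$ with the following property. Suppose that
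$$d=2\text{ and }\lambda\ge1,\qquad\text{or}\qquad d\ge2\text{ and }|\lambda-\lambda_c|<\varepsilon_d.$$
Then there are $\chi(\lambda)>0$, $C(\lambda)>0$ and $s(\lambda)\ge0$, with $s(\lambda)=0$ exactly when $\lambda=\lambda_c$, such that as $v\to\infty$:

**(a)** Conditionally on $Z$ being bounded and $V>v$,
$$\big(Z,\ \chi V^{-1/2}d_{\mathbb H^d},\ \mathrm{vol}/V\big)\longrightarrow\mathcal T$$
in distribution for the Gromov–Hausdorff–Prokhorov topology. The same holds for $Z^{\rm typ}$.

**(b)** The volume tails satisfy
$$\mathbb P(Z\text{ bounded},\,V>v)\sim C\!\int_v^\infty\! x^{-3/2}e^{-sx}dx,\qquad \mathbb P(|Z^{\rm typ}|>v)\sim \frac C\gamma\int_v^\infty\! x^{-5/2}e^{-sx}dx.$$

**Theorem 2.** Let $d\ge2$.

**(a)** At $\lambda=\lambda_c$ we have $\chi=\sqrt\omega$, and
$$\mathbb P(V>v)\sim A\sqrt{\frac2{\pi\omega v}},\qquad \mathbb P\big(Z\not\subset B(o,r)\big)\sim\frac{2A}{\omega r}.$$

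**(b)** As $\lambda\to\lambda_c$, $s(\lambda)\sim(\lambda-\lambda_c)^2/(2\omega)$.

**(c)** As $\lambda\uparrow\lambda_c$,
$$\mathbb P(Z\text{ unbounded})\sim\frac{2A}\omega(\lambda_c-\lambda),\qquad \gamma(\lambda)-p_d(\lambda)\sim\frac{2A}{3\omega^2}(\lambda_c-\lambda)^3.$$

So Kendall's conjecture fails in $\mathbb H^d$ for every $d$, and formula (2) fails immediately below $\lambda_c$. The theorems do not cover intensities far below $\lambda_c$, or far above it when $d\ge3$.

### Method

We cut the cell at narrow places and obtain an exact Galton–Watson tree of convex blocks (§2). Independence comes from a version of Nummelin splitting [N].

The main difficulty is to exclude one giant, possibly round, block in a large cell. We reduce this to a non-wetting property of the volume-tilted process (§3, §5). That property is trivial at $\lambda_c$. In the plane we prove it by a deformation in the spirit of Mermin and Wagner (§4).

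The passage from small blocks to the tree limit (§6, §7) is modelled on subcritical graph classes [PSW]. A related tree limit for Brownian bridges in $\mathbb H^d$ is in [CM].

**Notation.** We write $|x|=d(o,x)$ for a point $x$, $K\vee K'$ for the closed convex hull of $K\cup K'$, and $N_1(K)$ for the closed $1$-neighbourhood of $K$. Counting each hyperplane with both of its sides turns $\mu$ into a measure $\vec\mu$ on half-spaces. Constants $c,C$ may change from line to line.

## 2. A Galton–Watson decomposition

### Prisms and joints

Let $\Delta$ be a compact $(d-1)$-simplex in a hyperplane $\Pi$. The *prism* $F$ with *waist* $\Delta$ is the union of the lines orthogonal to $\Pi$ through $\Delta$. It is bounded by $d$ hyperplanes, its *walls*. We label the walls and call one side of $\Pi$ the front. Then $\Pi$ cuts $F$ into closed front and back halves $F^+$ and $F^-$.

Suppose that convex sets $P_1\subset F^-$ and $P_2\subset F^+$ both contain $\Delta$. Every segment from $P_1$ to $P_2$ crosses $\Delta$. Hence
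$$P_1\cup P_2\text{ is convex},\qquad W(P_1\cup P_2)=W(P_1)+W(P_2)-W(\Delta).\tag{4}$$
Also, a convex set that agrees with $F^\pm$ near $\Delta$ is contained in $F^\pm$.

Small perturbations of the walls again bound a prism, since $\Pi$ is determined by the Lorentz-orthogonal complement of their normals. The isometry group acts freely and properly on prisms. So prisms have local coordinates $gF_a$, with $g$ an isometry and $a$ a shape. In these coordinates $\vec\mu^{\otimes d}=dg\,\mathfrak m(da)$, where $dg$ is Haar measure.

Fix an oriented line, the *axis*. Take a very thin prism $F$ whose waist is orthogonal to the axis and meets it at an interior point. Let $F'$, with waist $\Delta'$, be its forward translate by $1/10$ along the axis. Put $J=F^+\cap F'^-$. The following open conditions hold.

1. $\Delta'\subset\operatorname{int}F^+$, $\Delta\subset\operatorname{int}F'^-$ and $\operatorname{diam}J<1/4$.
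2. The axis crosses both waists and is at positive distance from all $2d$ walls.
3. The $C^1$ function $|J|$ has nonzero derivative when $F'$ is translated along the axis. Indeed, forward translation enlarges $F'^-$ and moves the facet $\Delta'$ outwards.

After a small generic perturbation we also have:

4. The $\binom{2d}2$ Lorentz products of the outer unit normals of the walls are distinct.

Call this the *reference pair*. Choose small relatively compact neighbourhoods $\mathsf S,\mathsf S'$ of its two shapes and $U$ of its relative position. A *joint* is a pair
$$(F,F')=(gF_a,\,ghF_b),\qquad a\in\mathsf S,\quad b\in\mathsf S',\quad h\in U,$$
with $g$ arbitrary. We identify it with the polytope $J=F^+\cap F'^-$. By (4), $F\cap F'=F^-\cup J\cup F'^+$.

We take the neighbourhoods so small that the products in condition 4 range over disjoint intervals. Then a joint is determined by the set of its $2d$ half-spaces. Moreover, if the half-spaces of one of its prisms belong to another joint, they form a prism of that joint too.

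We call $J$ a *joint of* a polyhedron $P$ if $P$ agrees with $F\cap F'$ on a neighbourhood of $N_1(J)$.

**Lemma 3.** Distinct joints $J,\tilde J$ of $P$ are at distance greater than $1$.

*Proof.* If the distance is at most $1/2$, then $\tilde J\subset N_1(J)$. The two joints then have the same walls, so they coincide.

Suppose the distance lies in $(1/2,1]$, and let $z$ be the midpoint of a shortest segment between them. Say $z\in F'^+$; the case $z\in F^-$ is symmetric. Consider the points of $F'^+$ at the same distance from $\Delta'$ as $z$. They form a subset of $P$ that touches all walls of $F'$ and has diameter at most $\cosh(1/2)/4<1/2$. This set lies in $N_1(\tilde J)$. So $F'$ is a prism of $\tilde J$ and the two joints share a waist, a contradiction. ∎

### Marks

By condition 3, after shrinking the neighbourhoods, there is a compact interval $I\subset(0,\infty)$ around the reference volume with the following property. For all $a,b$, the image of $dh|_U$ under $h\mapsto|J|$ has a density $p_{a,b}$ with $c\le p_{a,b}\le C$ on $I$. Put
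$$w(J)=W(J)-W(\Delta)-W(\Delta'),\qquad q(J)=\frac{\kappa\, e^{\lambda w(J)}\,\mathbf 1_I(|J|)}{|I|\,p_{a,b}(|J|)}.$$
Fix $\kappa>0$ so small that $q\le1/2$ for all $\lambda$ in the bounded range under consideration. By construction,
$$q(J)e^{-\lambda w(J)}\,dh=\kappa\int\mathrm{Unif}_I(dv)\,\pi_{a,b,v}(dh),\tag{5}$$
where $\pi_{a,b,v}$ is a probability measure on $\{h:|J|=v\}$.

Give every set of $2d$ hyperplanes of the process an independent uniform variable on $[0,1]$. *Mark* a joint of $Z$ if $o\in F^-$ and its variable is at most $q(J)$. Removing the marked joints cuts $Z$ into convex pieces, arranged in a tree. Let $Q_\varnothing$ be the piece containing $o$.

### Blocks

An *exit* of a polytope $Q$ is a prism $F=gF_a$, $a\in\mathsf S$, such that $Q$ agrees with $F^-$ near $N_1(\Delta)$. An *entry* is defined in the same way with $F^+$ and $\mathsf S'$.

A *root block* is a compact polytope $Q\ni o$ with $k(Q)\ge0$ specified exits having distinct waists. A *block* is the same, with an entry $F_b$ in standard position in place of $o$. We order the exits by any measurable rule.

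Facets other than the specified waists are *real*, and $f(Q)$ is their number. Define measures on root blocks and on blocks by
$$\beta_0(dQ)=\lambda^{f(Q)}e^{-\lambda W(Q)}\prod_J(1-q(J))\,dQ,$$
$$\beta(dQ)=\kappa\,\lambda^{f(Q)}e^{-\lambda W(Q)}\prod_J(1-q(J))\,\mathfrak m(db)\,dQ.$$
Here $dQ$ is the product of $\vec\mu$ over the unordered real facets other than the entry walls, times counting measure on the choice of exits. The products run over joints of $Q$ that have real walls and have $o$, respectively the entry waist, behind them.

**Proposition 4.** On $\{Z\text{ bounded}\}$, the law of the marked cell is the image under gluing of
$$\sum_{\text{finite plane trees}}\beta_0(dQ_\varnothing)\prod_{u\ne\varnothing}\beta(dQ_u)\,\mathrm{Unif}_I(dv_u)\,\pi_{a_u,b_u,v_u}(dh_u).$$
Here $k(Q_u)$ must equal the number of children of $u$. The joint $J_u$ leading to $Q_u$ has volume $v_u$. Its shapes $a_u$ and $b_u$ are those of the parent's exit and of the entry of $Q_u$.

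*Proof.* By Mecke's formula, the law of $Z$ on compact polytopes $P\ni o$ is
$$\lambda^{f(P)}e^{-\lambda W(P)}\,dP.\tag{6}$$
Each joint facing away from $o$ contributes a further factor $q$ or $1-q$.

By Lemma 3, cutting produces blocks, and each unmarked joint is a joint of exactly one block. Conversely, take any tree of blocks and any $h_u\in U$. By (4), gluing gives a convex polytope in which the inserted pieces are joints. A joint is determined by its walls, so cutting and gluing are inverse operations.

Facets are convex, and none meets both waists of a joint. So each facet of $P$ is a real facet of exactly one block. Hence $\lambda^{f(P)}dP$ factorizes, with the entry walls of $Q_u$ contributing $dh_u\,\mathfrak m(db_u)$. By (4), $W(P)=\sum W(Q_u)+\sum w(J_u)$. Each marked joint therefore contributes the left side of (5). ∎

Put $X=|Q|+v$, where $v$ is uniform on $I$, and define
$$\Phi(s,y)=\int e^{sX}y^k\,d\beta\,d\mathrm{Unif}_I,\qquad\Phi_0(s,y)=\int e^{s|Q|}y^k\,d\beta_0.$$
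Let $T(s)$ be the total weight of finite trees of non-root blocks, with a factor $e^{sX}$ at each vertex. By induction on the height, $T(s)$ is the least $y\in[0,\infty]$ with $\Phi(s,y)\le y$. Moreover,
$$T(s)=\Phi(s,T(s)),\qquad\mathbb E[e^{sV};Z\text{ bounded}]=\Phi_0(s,T(s)).\tag{7}$$

Put $\|Q\|=|Q|+W(Q)+f(Q)$. Then $\operatorname{diam}Q\le\|Q\|$. Both $k(Q)$ and the number of joints in $Q$ are at most $C|Q|$. Finally,
$$\beta_0(k=1)>0,\qquad\beta(k=j)>0\quad(j=0,1,2).\tag{8}$$
To see this, place one copy of the reference joint far along a ray from $o$, and two more much farther out on distinct nearby rays. With positive probability, the hyperplanes meeting a large ball are exactly the walls of three joints close to these. For $\lambda\ge\lambda_c$ the cell is bounded, and any subset of the three is the set of marked joints with positive probability. The measures for different $\lambda$ are equivalent, so (8) holds for all $\lambda$.

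## 3. Tilting by the volume

In §§3–5 we assume $\lambda\ge\lambda_c$. Put
$$s_*=\sup\{s\ge0:\mathbb Ee^{sV}<\infty\}.$$
This is finite, because $\mathbb P(B\subset Z)=e^{-\lambda W(B)}\ge e^{-C|B|}$ for large balls $B$ about $o$. Call $s$ *admissible* if $s=0$ or $0<s<s_*$. **Constants in §§3–5 do not depend on the admissible $s$.**

Let $K$ be closed and convex. Let $\mathbb P_K$ be the law of the Poisson process of hyperplanes missing $K$, and let $Z_K$ be its cell containing $K$. For a Borel set $D$, let $\nu_{K,D}$ be the probability measure proportional to $e^{s|Z_K\cap D|}\mathbb P_K$, whenever the normalization is finite. It is always finite for compact $K$.

Write $\nu_K=\nu_{K,\mathbb H^d}$. For compact $K$ put $G(K)=e^{-\lambda W(K)}\mathbb E_Ke^{s|Z_K|}$, which is decreasing in $K$. Let $\mathcal F(K)$ be generated by the hyperplanes meeting $K$ and the uniform variables attached to sets of them. We write $H^+$ for the half-space cut off by a hyperplane $H$.

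**Lemma 5.** Let $K\subset K'$ and $D\subset D'$.

(i) Increasing functions are positively correlated under $\nu_{K,D}$.

(ii) Under $\nu_{K,D}$, given $\mathcal F(K')$, the other hyperplanes have law $\nu_{K',D\cap P}$, where $P\supset K$ is the cell cut out by the revealed hyperplanes.

(iii) $\nu_{K,D}$ stochastically dominates $\nu_{K',D'}$, and $\mathbb P_K$ dominates both.

*Proof.* The Papangelou intensity at $H$ is $\lambda e^{-s|Z_K\cap D\cap H^+|}$, which increases with the configuration. Finite point processes with this property have positive correlations [GK]. This proves (i) for bounded $D$, since the hyperplanes missing a large ball form an independent Poisson process. General $D$ follows by convergence in total variation.

Part (ii) follows from $Z_K=P\cap Z_{K'}$.

For (iii), enlarging $D$ tilts the measure by a decreasing function, so (i) gives monotonicity in $D$. Combining this with (ii) gives monotonicity in $K$. Finally, $\mathbb P_K=\nu_{K,\emptyset}$. ∎

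The next argument is borrowed from percolation [Hu].

**Lemma 6.** For $|x|=r$, $\ \tau(r):=\nu_o(x\in Z)\le e^{-(d-1)r}$.

*Proof.* For $s=0$ we have $\tau(r)=e^{-\lambda r}$. Otherwise $\tau$ is decreasing, so $\tau(r)|B(o,r)|\le\nu_o[V]<\infty$. Since $\tau(r)=G([o,x])/G(o)$, invariance and Lemma 5(i) give $\tau(r+r')\ge\tau(r)\tau(r')$. Now let $j\to\infty$ in $\tau(r)\le\tau(jr)^{1/j}$. ∎

We say that **non-wetting** holds at $\lambda$ if there are $r_0,c>0$ such that
$$\nu_K\big[e^{-s|Z_K\cap H^+|}\big]\ge c\tag{NW}$$
for all admissible $s$, all compact convex $K$, and all half-spaces $H^+$ with $d(K,H^+)\ge r_0$.

At $\lambda_c$ we have $\mathbb EV=\infty$. So $s_*=0$ and (NW) is trivial there, in every dimension.

## 4. Non-wetting in the plane

**Proposition 7.** If $d=2$, then (NW) holds for every $\lambda\ge1$.

The idea is that a boundary staying far from a line could be stretched along that line at almost no cost. This would contradict Lemma 6.

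*Proof.* Let $L$ be a line bounding a closed half-plane $L^-$. In the other half-plane use coordinates $(x,y)$, where $x$ is the projection to $L$ and $1/\sinh y=\sinh d(\cdot,L)$. A line in this half-plane whose ends project to $\xi\pm u$ cuts off the set
$$H^+_{\xi,u}=\{\cosh(x-\xi)\cosh y<\cosh u\}.$$
These lines have intensity $\lambda\,d\xi\,du/(2\sinh^2u)$. To check this, use the upper half-plane with $L$ the imaginary axis. There $\mu=da\,db/(a-b)^2$ in terms of the endpoints, and $a,b=e^{\xi\pm u}$.

Outside $L^-$, the cell $Z_{L^-}$ has the form $\{y\ge Y(x)\}$. Its area in the strip $S_\ell=\{0\le x\le\ell\}$ is $\int_0^\ell dx/\sinh Y(x)$. Put
$$\Xi(\ell)=\mathbb E_{L^-}\,e^{s|Z_{L^-}\cap S_\ell|}.$$

**Step 1: the free energy.** Define $\Xi_M$ in the same way, with the strip truncated at distance $M$ from $L$. By positive correlations, $\Xi$ and $\Xi_M$ are supermultiplicative.

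The two truncated strips over $[0,\ell]$, one on each side of $L$, form a convex set. A line that meets both this set and $L$ must meet $[0,\ell]$ or one of the two end segments. Such lines have measure at most $\ell+4M$. Forbidding them and using Lemma 6 gives
$$e^{-\lambda(\ell+4M)}\,\Xi_M(\ell)^2\le G([0,\ell])\le G(o)\,e^{-\ell}.$$
Supermultiplicativity now gives $\Xi_M(\ell)\le e^{(\lambda-1)\ell/2}$. Letting $M\to\infty$, we see that $\Xi$ is finite and that
$$\varphi:=\lim_{\ell\to\infty}\ell^{-1}\log\Xi(\ell)\in[0,(\lambda-1)/2].\tag{9}$$

**Step 2: stretching.** Let $\Xi^\varepsilon$ be defined like $\Xi$, using only the lines with $u\le\varepsilon$. Apply the map $(\xi,u)\mapsto(2\xi,2u)$ to these lines. Since $\sinh2u\ge2\sinh u$, the image process dominates the Poisson process of lines with $u\le2\varepsilon$.

If $\cosh a\cosh y\ge\cosh u$, then $\cosh2a\cosh2y\ge\cosh2u$, because
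$$\cosh2a\cosh2y=2\cosh^2\!a\cosh^2\!y-1+2\sinh^2\!a\sinh^2\!y.$$
So the new boundary satisfies $Y'(2x)\le2Y(x)$. Since $Y\le\varepsilon$, we also have
$$\frac1{\sinh Y}-\frac2{\sinh2Y}=\frac{\tanh(Y/2)}{\cosh Y}\le\frac\varepsilon2.$$
Therefore $\Xi^{2\varepsilon}(2\ell)\ge e^{-s\varepsilon\ell/2}\,\Xi^\varepsilon(\ell)$.

Let $\mathcal E_{\varepsilon,\ell}$ be the event that no line with $u>\varepsilon$ meets $S_\ell$. As $\ell\to\infty$,
$$\log\mathbb P_{L^-}(\mathcal E_{\varepsilon,\ell})=-\tfrac\lambda2(\coth\varepsilon-1)\ell+O(1).$$
By definition,
$$\nu_{L^-,S_\ell}(\mathcal E_{\varepsilon,\ell})=\frac{\mathbb P_{L^-}(\mathcal E_{\varepsilon,\ell})\,\Xi^\varepsilon(\ell)}{\Xi(\ell)},\qquad\Xi(2\ell)\ge\mathbb P_{L^-}(\mathcal E_{2\varepsilon,2\ell})\,\Xi^{2\varepsilon}(2\ell).$$
Choose $\varepsilon=1/(2\lambda+2s_*)$. Combining these relations with $2\coth2\varepsilon=\coth\varepsilon+\tanh\varepsilon$ and (9), we get
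$$\limsup_{\ell\to\infty}\frac1\ell\log\nu_{L^-,S_\ell}(\mathcal E_{\varepsilon,\ell})\le\varphi-\frac\lambda2+\frac\lambda2\tanh\varepsilon+\frac{s\varepsilon}2\le-\frac14.\tag{10}$$

**Step 3: conclusion.** Let $B_R$ be the ball of radius $R\ge1$ about the point $\xi$ of $L$. Put
$$\varrho_R=\nu_{L^-,B_R}\big[\exp(-s|Z_{L^-}\cap H^+_{\xi,\varepsilon}|)\big].$$
This does not depend on $\xi$. Consider the lines with $u>\varepsilon$ and $\xi\in[R,\ell-R]$ under $\nu_{L^-,S_\ell}$. By Mecke's formula and Lemma 5(iii), their intensity is at most $\varrho_R$ times the Poisson intensity.

For a positively correlated process with diffuse intensity, a void probability is at least $e^{-\text{mean}}$; to see this, partition the set finely. Hence
$$\log\nu_{L^-,S_\ell}(\mathcal E_{\varepsilon,\ell})\ge-\varrho_R\,\tfrac\lambda2(\coth\varepsilon-1)\ell-O(1).$$
By (10), $\varrho_R\ge\varepsilon/(2\lambda)$ for every $R\ge1$.

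Define $r_0$ by $\sinh r_0\sinh\varepsilon=1$. If $d(K,H^+)\ge r_0$, choose $L^-\supset K$ at distance exactly $r_0$ from $H^+$. Then $H^+=H^+_{\xi,\varepsilon}$ for some $\xi$. Lemma 5(iii) gives $\nu_{K,B_R}[e^{-s|Z_K\cap H^+|}]\ge\varrho_R$. Let $R\to\infty$. ∎

## 5. Non-wetting implies small blocks

In this section $d\ge2$ is arbitrary and we assume (NW).

Let $z_0$ be the point where the axis crosses the first waist of the reference pair. Let $E^-$ and $E^+$ be the half-spaces orthogonal to the axis that begin at distance $R$ behind and ahead of $z_0$.

By condition 2 we can fix a large $R$ and a small compact neighbourhood $\mathcal U$ of the reference walls with the following properties. For every joint in $\mathcal U$,
$$q\ge q_0>0,\qquad N_1(J)\subset B(z_0,2),\qquad E^-\subset F^-,\qquad E^+\subset F'^+,$$
and all its walls are at distance at least $c$ from $E^-\vee E^+$.

A *site* is an image of this configuration under an isometry. We denote it by its centre $z$. A compact convex set $K$ is *slim* at the site if $z\in K\subset E^-\vee E^+$.

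Let $\mathcal J_z$ be the event that exactly $2d$ hyperplanes meet $B(z,3)$, that they form a joint in the site's copy of $\mathcal U$, and that their uniform variable is at most $q_0$.

**Lemma 8.** There is $p>0$ such that, for $K$ slim at $z$, any $D$, and any $(F,F')\in\mathcal U$,
$$\mathbb E_K\big[e^{s|Z_K\cap D\cap F\cap F'|};\,B(z,3)\subset Z_K\big]\ge p\,\mathbb E_K\big[e^{s|Z_K\cap D|}\big].\tag{11}$$
Moreover, $\nu_{K,D}(\mathcal J_z)\ge p$.

*Proof.* Put $K'=K\vee B(z,3)$. The ratio of the two expectations is at least
$$\nu_{K,D}\big(B(z,3)\subset Z_K\big)\cdot\nu_{K',D}\big[e^{-s|Z_{K'}\setminus(F\cap F')|}\big].$$
The first factor is at least $e^{-\lambda W(B(z,3))}$, by Lemma 5(iii).

The set $K_\infty=E^-\vee E^+\vee B(z,3)$ has only the ideal points of $E^-$ and $E^+$. The closed ideal caps cut off by walls in $\mathcal U$ form a compact set disjoint from these. Cover that set by the open caps of finitely many half-spaces $H_1^+,\dots,H_j^+$, each at distance at least $r_0$ from $K_\infty$.

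The complement of $F\cap F'$ then lies in $\bigcup_iH_i^+$ together with a fixed ball $B$. By Lemma 5 and (NW), the second factor is at least $e^{-s_*|B|}c^j$. This proves (11).

Integrating (11) over $\mathcal U$ with Mecke's formula gives the last claim, after decreasing $p$. ∎

**Lemma 9.** For compact convex $K$, $\ \nu_{K,D}(x\in Z_K)\le Ce^{-(d-1)d(x,K)}$.

*Proof.* By Lemma 5(iii) it suffices to bound $G(K\vee x)/G(K)$, and we may assume $d(x,K)>2R$. Place a site $z$ along the shortest segment from $K$ to $x$, at distance $R$ from $K$. Let $F$ be the first prism of its reference pair, so that $K\subset F^-$, $x\in F^+$ and $z\in\Delta$.

The four sets $K'=\{z\},\ K\vee z,\ z\vee x,\ K\vee x$ are slim. Let $Z(z)$ be the cell containing $z$, and put
$$G'(K')=\mathbb E\big[e^{s|Z(z)\cap F|};\,K'\cup\Delta\subset Z(z)\big].$$
By (11), $pG\le G'\le G$ on these four sets.

A hyperplane that misses $\Delta$ meets at most one of $F^-$ and $F^+$. Independence therefore gives
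$$G'(K\vee x)\,G'(z)=G'(K\vee z)\,G'(z\vee x).$$
Hence $G(K\vee x)\le p^{-2}G(K)\,\tau(d(z,x))$, and Lemma 6 finishes the proof. ∎

**Proposition 10.** There are $\varepsilon,C>0$ such that $\nu_o[e^{\varepsilon\|Q_\varnothing\|}]\le C$ for all admissible $s$.

*Proof.* We choose a large integer $m$ and then a large $\ell$. Put $\ell'=\ell/(m+1)$. In Steps 1–3, constants do not depend on $m$ or $\ell$.

**Step 1: an exploration.** For $j\ge1$, let $\mathcal Y_j$ be a maximal $1$-separated subset of the sphere of radius $j\ell$ about $o$. Call $x\in\mathcal Y_{j+1}$ a *successor* of $y\in\mathcal Y_j$ if $[o,x]$ crosses the sphere of radius $j\ell$ within distance $2$ of $y$. Each $y$ has at most $M=Ce^{(d-1)\ell}$ successors.

On $[o,x]$ place outward-pointing sites $z_1,\dots,z_m$ with $|z_i|=j\ell+i\ell'$. Call $x$ *open* if $Z$ meets $B(x,1)$ and none of the events $\mathcal J_{z_i}$ occurs. Declare all of $\mathcal Y_1$ *alive*, and declare every open successor of an alive point alive.

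We claim that $x\in\mathcal Y_{j+1}$ is alive whenever $Q_\varnothing$ contains a point $x'\in B(x,1)$ with $|x'|=|x|$. By convexity and induction on $j$, the point $x$ is a successor of an alive point. The segment $[o,x']\subset Z$ meets each $B(z_i,3)$. So $\mathcal J_{z_i}$ would produce a marked joint separating $o$ from $x'$. Hence $x$ is open, which proves the claim. It follows that
$$Q_\varnothing\subset\bigcup_{y\text{ alive}}B(y,\ell+1).\tag{12}$$

Fix $y\in\mathcal Y_j$, put $r=j\ell$, and let $\zeta_y$ be the number of open successors of $y$. For a successor $x$, let $\Omega_x\ni o$ be the half-space whose boundary is orthogonal to $[o,x]$ at radius $r+1$. We will show that
$$\nu_o[\zeta_y\mid\mathcal F(K)]\le1/4\tag{13}$$
for every compact convex $K$ such that $B(o,r+1)\subset K\subset\Omega_x$ for all successors $x$.

Call the hyperplanes meeting $K$ *old*, and let $D\ni o$ be the cell they cut out. The other hyperplanes have conditional law $\nu_{K,D}$. Only successors $x$ with $D\cap B(x,1)\ne\emptyset$ can be open. Call such an $x$ *spoiled* if an old hyperplane meets one of the balls $B(z_i,3)$.

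**Step 2: at most $Ce^{(d-1)\ell-\ell'}$ successors are spoiled.** Seen from $o$, a hyperplane $H$ covers a spherical cap. Let $\theta_H$ be its centre and $\rho_H$ its angular radius, so that $\cos\rho_H=\tanh d(o,H)$. A point at radius $t$ in direction $\theta$ is cut off by $H$ exactly when $\tanh t\,\cos\angle(\theta,\theta_H)>\cos\rho_H$.

A hyperplane that meets both $\Omega_x$ and $B(z_i,3)$ passes within bounded distance of the point $[o,x]\cap\partial\Omega_x$, because triangles are thin. It therefore has $\rho_H\ge\rho_0:=ce^{-r}$. Define the $1$-Lipschitz function
$$\psi(\theta)=\max\{\rho_H-\angle(\theta,\theta_H):\ H\text{ old},\ \rho_H\ge\rho_0\}.$$
Let $\theta_x$ be the direction of a spoiled $x$. Since an old hyperplane meets some $B(z_i,3)$, we have $\psi(\theta_x)\ge-Ce^{-r-\ell'}$. Since $D$ meets $B(x,1)$, the cutting criterion gives $\psi(\theta_x)\le Ce^{-r-\ell'}$.

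The directions of the successors are $ce^{-r-\ell}$-separated. So it suffices to show that, for $\delta=C'e^{-r-\ell'}$, the set
$$\Sigma=\{\theta:\ \angle(\theta,\theta_y)\le Ce^{-r},\ |\psi(\theta)|\le\delta\}$$
has measure at most $Ce^{-(d-1)r-\ell'}$.

Let $\theta\in\Sigma$, let $H$ attain the maximum, and put $\phi=\angle(\theta,\theta_H)\in[\rho_0/2,2]$. Consider the rotations $\mathcal R_t$ by angle $\pm t$ in the coordinate planes. The derivatives of $\langle\mathcal R_t\theta,\theta_H\rangle$ at $t=0$, one for each plane, have squares summing to $\sin^2\phi$. The second derivatives are bounded by $1$.

So one of these rotations decreases $\phi$ by at least $ct$ for all $0\le t\le c\rho_0$. For that rotation, $\psi(\mathcal R_t\theta)>\delta$ whenever $C\delta\le t\le c\rho_0$. Split $\Sigma$ according to the rotation chosen. Each part has at least $c\rho_0/\delta\ge ce^{\ell'}$ disjoint rotated copies inside a cap of radius $Ce^{-r}$. This gives the bound.

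**Step 3: the probability of being open.** Fix a successor $x$. Put $K_0=K\vee B(x,1)$ and $\mathcal A=[B(x,1)]\setminus[K]$.

If $Z_K$ meets $B(x,1)$, then every hyperplane of the process in $[K_0]\setminus[K]$ belongs to $\mathcal A$. Deleting the hyperplanes in $\mathcal A$ can only increase the weight $e^{s|Z_K\cap D|}$. So for every event $\mathcal E$,
$$\begin{aligned}\nu_{K,D}\big(Z_K\cap B(x,1)\ne\emptyset,\ \mathcal E\big)&\le e^{\lambda\mu(\mathcal A)}\,\nu_{K,D}(K_0\subset Z_K)\,\tilde\nu(\mathcal E)\\&\le Ce^{-(d-1)\ell}\,\tilde\nu(\mathcal E).\end{aligned}\tag{14}$$
Here $\tilde\nu$ is $\nu_{K_0,D}$ superposed with an independent Poisson process on $\mathcal A$. The last inequality is Lemma 9. For spoiled $x$ we use (14) with $\tilde\nu(\mathcal E)\le1$.

For unspoiled $x$, let $\mathcal E$ be the event that all $\mathcal J_{z_i}$ fail. The measure of the hyperplanes meeting two balls of radius $3$ tends to $0$ as the distance between the balls grows. Also $\tilde\nu$ is dominated by the Poisson process. So with $\tilde\nu$-probability $1-o(1)$ as $\ell\to\infty$, no hyperplane meets two of the balls $B(x,1),B(z_1,3),\dots,B(z_m,3)$.

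Under $\nu_{K_0,D}$, reveal in turn the hyperplanes meeting $K_i=K_{i-1}\vee B(z_i,3)$. The set $K_{i-1}$ is slim at $z_i$, and $[K_i]=[K_{i-1}]\cup[B(z_i,3)]$. If no hyperplane revealed earlier meets $B(z_i,3)$, then $\mathcal J_{z_i}$ has conditional probability at least $p$, by Lemmas 5(ii) and 8. Thus $\tilde\nu(\mathcal E)\le(1-p)^m+o(1)$.

Summing over successors, the left side of (13) is at most
$$C\big(e^{-\ell'}+(1-p)^m+o(1)\big).$$
Choosing $m$ and then $\ell$ large proves (13).

**Step 4: exponential moments.** Seen from $o$, all balls attached to successors $x$ of $y$, and the complements of all their $\Omega_x$, lie within angle $Ce^{-r}$ of $y$. Colour $\mathcal Y_j$ with a bounded number $n_0$ of colours so that these cones are disjoint for points of the same colour.

Condition on $\mathcal F_j=\mathcal F(B(o,j\ell+1))$, which determines the alive points of $\mathcal Y_j$. Let $\mathcal N_j$ be their number. Reveal the alive points of one colour one at a time, adding their balls to the hull $K$. Then (13) applies at every step.

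For $0\le t\le1/M$, (13) gives $\nu_o[e^{t\zeta_y}\mid\mathcal F(K)]\le1+2t/4\le e^{t/2}$. Take $t=1/(n_0M)$ and apply Hölder's inequality over the colours. This gives
$$\nu_o[e^{t\mathcal N_{j+1}}\mid\mathcal F_j]\le e^{t\mathcal N_j/2}.$$
So $\exp(t\mathcal N_j+\frac t2\sum_{i<j}\mathcal N_i)$ is a supermartingale, and $\mathcal N=\sum_j\mathcal N_j$ has a uniform exponential moment. By (12), $|Q_\varnothing|+W(Q_\varnothing)\le C\mathcal N$.

It remains to count facets. There are at most $C^n$ possible alive sets of size at most $n$. For each of them, the number of hyperplanes meeting the balls in (12) is dominated by a Poisson variable of mean $Cn$. A union bound gives $\nu_o(\mathcal N\le n,\ f(Q_\varnothing)>C'n)\le e^{-n}$ for large $C'$. ∎

## 6. The tilted tree is critical

Call $\lambda$ *regular* if there are $s\in\mathbb R$ and $y,\varepsilon>0$ such that
$$\Phi(s,y)=y,\qquad\partial_y\Phi(s,y)=1,\qquad\int e^{s|Q|+\varepsilon\|Q\|}y^k\,d(\beta+\beta_0)<\infty.\tag{15}$$

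**Proposition 11.** If $\lambda\ge\lambda_c$ and (NW) holds, then (15) holds with $s=s_*$ and $y=y_*:=T(s_*)$.

*Proof.* By (7) and (8), every admissible $s$ has $0<T(s)<\infty$ and $T(s)\ge cT(s)^2$. So $y_*<\infty$ by monotone convergence.

By Proposition 10 there is $M$ with $\nu_o(|Q_\varnothing|\le M)\ge1/2$ for all admissible $s$. Hence
$$\Phi_0(s,T(s))\le2\int_{|Q|\le M}e^{s|Q|}T(s)^k\,d\beta_0\le2e^{s_*M}\big(y_*/T(0)\big)^{CM}.$$
Thus $\nu_o$ is defined at $s=s_*$. By Fatou's lemma, Proposition 10 holds there too. This is the required bound for $\beta_0$.

Next consider the event $k(Q_\varnothing)=1$, and let $Q_1$ be the child block. Unmarking the joint between the two multiplies the weight by $(1-q)/q\ge1$. It produces a root block $Q'$ with $\|Q'\|\ge\|Q_1\|$. Each configuration arises in at most $C|Q'|$ ways. So for small $\varepsilon$,
$$\nu_o\big[e^{\varepsilon\|Q_1\|};\,k(Q_\varnothing)=1\big]\le C\nu_o\big[|Q_\varnothing|\,e^{\varepsilon\|Q_\varnothing\|}\big]<\infty.$$
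By Proposition 4 and (8), this is the required bound for $\beta$. In particular, $\Phi$ and $\Phi_0$ are analytic near $(s_*,y_*)$.

If $\partial_y\Phi(s_*,y_*)>1$, then $\Phi(s_*,y)<y$ for some $y<y_*$. This contradicts the minimality of $T(s_*)$. If $\partial_y\Phi(s_*,y_*)<1$, then $\Phi(s,y)\le y$ for some $(s,y)$ close to $(s_*,y_*)$ with $s>s_*$. Then $\mathbb Ee^{sV}\le\Phi_0(s,y)<\infty$, which contradicts the definition of $s_*$. ∎

So every $\lambda\ge1$ is regular when $d=2$, and $\lambda_c$ is regular in every dimension.

Now let $\lambda$ vary near $\lambda_c$. The densities of $\beta$ and $\beta_0$ with respect to their critical versions are holomorphic in $\lambda$ and bounded by $e^{C|\lambda-\lambda_c|\,\|Q\|}$. Hence $\Phi$ and $\Phi_0$ are jointly analytic near $(\lambda,s,y)=(\lambda_c,0,y_*)$.

At that point $\Phi-y$ has a double zero in $y$, with $\partial_y^2\Phi>0$ and $\partial_s\Phi>0$. By Weierstrass preparation, its nearby zeros are
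$$y=y_1(\lambda,s)\pm y_2(\lambda,s)\sqrt{s(\lambda)-s},$$
where $y_1$, $y_2>0$ and $s(\lambda)$ are real analytic, and $s(\lambda_c)=0$. Taking $s=s(\lambda)$ shows that **all $\lambda$ near $\lambda_c$ are regular**.

Since $\Phi$ is strictly convex in $y$, $T(s)$ is the smaller of the two zeros. So (7) gives, for $(\lambda,s)$ near $(\lambda_c,0)$ with $s\le s(\lambda)$,
$$\mathcal L(\lambda,s):=\mathbb E_\lambda[e^{sV};Z\text{ bounded}]=\mathfrak a(\lambda,s)-\mathfrak b(\lambda,s)\sqrt{s(\lambda)-s},\tag{16}$$
where $\mathfrak a$ and $\mathfrak b$ are analytic and $\mathfrak b>0$.

## 7. Proof of Theorem 1

Let $\lambda$ be regular, with $(s,y)$ as in (15). Define a law $\hat{\mathbb P}$ as follows. The root block has law $e^{s|Q|}y^k\beta_0/\Phi_0(s,y)$. All other vertices are independent with law $e^{sX}y^{k-1}\beta\otimes\mathrm{Unif}_I$. The joints are drawn from the kernels $\pi$.

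By (15), these are probability laws with exponential moments, and the offspring mean is $1$. On a finite tree the powers of $y$ cancel. So Proposition 4 gives
$$\mathbf 1_{\{Z\text{ bounded}\}}\,d\mathbb P=\Phi_0(s,y)\,e^{-sV}\,d\hat{\mathbb P}.\tag{17}$$
Let $\sigma^2>0$ be the offspring variance, and put $\bar x=\hat{\mathbb E}X$ and $\bar k=\hat{\mathbb E}k(Q_\varnothing)$. Fix $\delta>0$ and put $I_v=[v,v+\delta)$.

**Lemma 12.** Let $c_1=\sqrt{\bar x/(2\pi\sigma^2)}$. Then $\hat{\mathbb P}(V\in I_v)\sim\bar k\,c_1\delta\,v^{-3/2}$. Given $V\in I_v$, with probability tending to $1$, one subtree of the root carries all but $v^{1/3}$ of the volume.

*Proof.* Let $V_1$ be the volume of one subtree, and let $(k_i,X_i)$ be independent copies of $(k,X)$. The cycle lemma gives
$$\hat{\mathbb P}(V_1\in I_v)=\sum_{n\ge1}\frac1n\,\hat{\mathbb P}\Big(\sum_{i\le n}k_i=n-1,\ \sum_{i\le n}X_i\in I_v\Big).\tag{18}$$
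By (8), $k$ has span $1$. Also $X$ has an independent summand with a smooth density on $I$. So the characteristic function of $(k,X)$ has modulus less than $1$ on $[-\pi,\pi]\times\mathbb R$ away from $0$, and it is $O(1/|t|)$ in the second variable $t$. By Fourier inversion, the probability on the right of (18) equals
$$\frac\delta n\Big(\mathfrak g\Big(0,\frac{v-n\bar x}{\sqrt n}\Big)+o(1)\Big),$$
uniformly in $v$. Here $\mathfrak g$ is the centred Gaussian density with the covariance of $(k,X)$.

Since $\int\mathfrak g(0,t)\,dt=(2\pi\sigma^2)^{-1/2}$, the terms with $|v-n\bar x|\le M\sqrt v$ contribute $(c_1+o(1))\delta v^{-3/2}$ as $v\to\infty$ and then $M\to\infty$. The terms with $n<v/(2\bar x)$ are exponentially small.

For the remaining terms, split the sums into two halves. One half of $\sum X_i$ must deviate from its mean by at least $|v-n\bar x|/3$. Apply Chebyshev's inequality to that half and the local bound $C/n$ to the other. The probability is then at most $C(v-n\bar x)^{-2}$, so these terms total $O(M^{-1}v^{-3/2})$. We conclude that $\hat{\mathbb P}(V_1\in I_v)\sim c_1\delta v^{-3/2}$.

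The root has volume and degree at most $\log^2v$, outside an event of superpolynomially small probability. Then on $\{V\in I_v\}$ some subtree has volume at least $v/(2\log^2v)$. The probability that, in addition, a second subtree has volume above $v^{1/4}$ is $O(v^{-3/2-1/8}\log^Cv)$. Summing over the choice of the large subtree proves both claims. ∎

**Lemma 13.** There is $\alpha>0$ with the following property. For each $\varepsilon>0$ there are $c,C>0$ such that, for all $j\ge1$ and $t\ge0$,
$$\hat{\mathbb E}\sum_{u\text{ in generation }j}(1+X_u)\,\mathbf 1\Big\{\exists x\in Q_u\cup J_u:\ \big||x|-\alpha j\big|>\varepsilon j+t\Big\}\le Ce^{-c(j+t)}.$$

*Proof.* By the many-to-one formula, the left side is $\bar k$ times an expectation along a single ancestral line. The intermediate blocks on this line are i.i.d., biased by $k$, and each has a uniformly chosen exit. Realize each $h$ as a function of $(a,b,v)$ and an independent uniform variable.

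Let $z_i$ be the first vertex of the $i$-th entry waist, and put $D_{i,j}=d(z_i,z_j)$. A geodesic from $z_i$ to $z_l$ crosses all intermediate waists. So for $i<j<l$,
$$0\le D_{i,j}+D_{j,l}-D_{i,l}\le\tfrac12,\qquad1\le D_{i,i+1}\le\|Q_i\|+1.$$
Hence $\alpha=\lim_{n}\mathbb ED_{1,n+1}/n$ exists and is at least $1/2$.

Cut the line into stretches of a large fixed length $n$. This changes the distance by at most $1/2$ per stretch. The distances across the stretches are identically distributed and $1$-dependent, with exponential moments. Chernoff's bound, applied separately to the odd and the even stretches, gives the estimate. The end pieces also have exponential moments, and Cauchy–Schwarz absorbs the factor $1+X_u$. ∎

We use the following theorem of Broutin and Marckert [BM, Theorem 3]. Consider uniform plane trees with $n\to\infty$ vertices and prescribed degree sequences. Suppose the maximal degree is $o(\sqrt n)$, and the empirical offspring laws converge, together with their second moments, to a law of mean $1$ and variance $\sigma^2\in(0,\infty)$. Then the height process, multiplied by $\sigma/\sqrt n$, converges in distribution in $C[0,1]$ to twice the normalized Brownian excursion.

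**The tree of blocks.** Condition $\hat{\mathbb P}$ on $V\in I_v$. By Lemma 12, events of superpolynomially small probability remain negligible. Given the rest of the tree, the large subtree is a Galton–Watson tree conditioned on $V_1\in I_{v'}$, for some $v'\sim v$.

Before conditioning, its blocks in depth-first order form an initial segment of an i.i.d. sequence with exponential moments. Standard deviation bounds therefore give the following, with high conditional probability:

- The subtree has $n\sim v/\bar x$ vertices, and all its blocks have $\|Q\|\le\log^2v$.
- Its degree sequence satisfies the hypotheses of [BM].
- The depth-first partial sums of $X_u-\bar x$ are uniformly $o(v)$.

Given its degree sequence, the subtree is uniform, because the conditional law of its volume depends only on that sequence. So [BM] applies. With distances multiplied by $\sigma\sqrt{\bar x/v}$ and with the uniform measure on vertices, the tree converges to $\mathcal T$. The rest of the tree has $O(v^{1/3})$ vertices and is negligible.

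**Comparison with the cell.** Match each point of $Q_u\cup J_u$ with the vertex $u$. Let $x,x'$ be matched with $u,u'$, and let $u''$ be their last common ancestor. The segments $[o,x]$, $[o,x']$ and $[x,x']$ all meet $Q_{u''}\cup J_{u''}$. Hence
$$d(x,x')=|x|+|x'|-2d(o,Q_{u''})+O(\log^2v).$$
By Lemma 13, this is $\alpha$ times the tree distance between $u$ and $u'$, up to a uniform error $o(\sqrt v)$ in probability.

By the bound on partial sums, a volume-uniform point and a uniform vertex can be coupled so that their depth-first ranks differ by $o(v)$. By convergence of the height process, such vertices are at tree distance $o(\sqrt v)$. This proves the convergence in (a) under $\hat{\mathbb P}(\cdot\mid V\in I_v)$, with
$$\chi=\sigma\sqrt{\bar x}/\alpha.$$

**Removing the tilt.** Since $\mathbb P$ has finite mass, (17) and Lemma 12 force $s\ge0$. On each window $I_{v+j\delta}$, the densities $e^{-sV}$ and $e^{-sV}/V$ vary by a factor of at most $e^{s\delta}(1+\delta/v)$. Sum over $j\ge0$, let $v\to\infty$, and then let $\delta\to0$. Together with (1), this gives (a) and (b), with $C=\Phi_0(s,y)\,\bar kc_1$.

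We know that $s=0$ at $\lambda_c$. For $\lambda>\lambda_c$, part (b) and $\mathbb EV<\infty$ give $s>0$. For $\lambda$ slightly below $\lambda_c$, positivity follows from Theorem 2(b), whose proof below uses positivity only for $\lambda>\lambda_c$. ∎

## 8. Proof of Theorem 2

**Part (b).** Put $\mathfrak b_0=\mathfrak b(\lambda_c,0)$. Differentiating (16) at $s=0$ gives, as $\lambda\downarrow\lambda_c$,
$$\mathbb EV\sim\tfrac12\mathfrak b_0\,s(\lambda)^{-1/2},\qquad\mathbb EV^2\sim\tfrac14\mathfrak b_0\,s(\lambda)^{-3/2}.$$
Compare this with (3). Since $s(\lambda)$ is analytic, we get
$$\mathfrak b_0=A\sqrt{2/\omega},\qquad s(\lambda)=\varsigma(\lambda)^2,\qquad\varsigma(\lambda)\sim\frac{\lambda-\lambda_c}{\sqrt{2\omega}},\tag{19}$$
with $\varsigma$ analytic. This proves (b).

**Part (a).** At $\lambda_c$ we have $\hat{\mathbb P}=\mathbb P$, and Theorem 1 gives $\mathbb P(V>v)\sim2\bar kc_1v^{-1/2}$. Hence $1-\mathbb Ee^{-tV}\sim2\bar kc_1\sqrt{\pi t}$ as $t\downarrow0$. By (16), $2\bar kc_1\sqrt\pi=\mathfrak b_0$. This gives the stated volume tail, and also
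$$\bar k\sqrt{\bar x}/\sigma=A/\sqrt\omega.$$

Every generation $j\ge1$ has expected volume $\bar k\bar x$. So Lemma 13 gives $\mathbb E|Z\cap B(o,r)|\sim\bar k\bar x\,r/\alpha$. A direct computation gives
$$\mathbb E|Z\cap B(o,r)|=\omega_d\int_0^re^{-(d-1)t}\sinh^{d-1}t\,dt\sim Ar.$$
Thus $\bar k\bar x/\alpha=A$. Dividing the two identities yields $\chi=\sqrt\omega$.

By Kolmogorov's estimate, generation $j$ is nonempty with probability asymptotic to $2\bar k/(\sigma^2j)$. Lemma 13 then gives
$$\mathbb P\big(Z\not\subset B(o,r)\big)\sim\frac{2\bar k\alpha}{\sigma^2r}=\frac{2A}{\omega r}.$$

**Part (c).** Evaluate (16) at $s=0$. For $\lambda\ge\lambda_c$ it reads $\mathfrak a-\mathfrak b\varsigma=1$, and this identity extends analytically below $\lambda_c$. For $\lambda<\lambda_c$, (16) gives $\mathbb P(Z\text{ bounded})=\mathfrak a+\mathfrak b\varsigma$. Hence $\mathbb P(Z\text{ unbounded})=2\mathfrak b|\varsigma|$, and (19) gives the first claim.

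For the second claim, fix a small $t>0$. By (1),
$$\gamma(\lambda)=\mathbb E_\lambda\big[e^{-tV}/V;\ Z\text{ bounded}\big]+\int_{-t}^0\mathcal L(\lambda,s)\,ds.\tag{20}$$
We show that the first term is analytic at $\lambda_c$. By (6) and Hölder's inequality, two bounds at $\lambda_c$ suffice.

*First bound: for every $t'>0$ there is $\varepsilon>0$ with $\mathbb E\,e^{-t'V+\varepsilon(f(Z)+W(Z))}<\infty$.* We have $f(Z)+W(Z)\le\sum_u(\|Q_u\|+C)$. By (15), the strict inequality $\Phi(-t',y_*)<y_*$ persists when each block receives the extra weight $e^{\varepsilon(\|Q\|+C)}$ with $\varepsilon$ small. The total weight of trees is then at most $y_*$, and the root integral is finite.

*Second bound: $\mathbb EV^{-1-\delta}<\infty$ for $0<\delta<1/d$.* By (1) and mass transport, this expectation is at most the mean, per unit volume, of the sum of $|P|^{-\delta}$ over vertices $z$ of the tessellation and the $2^d$ cells $P$ at $z$. Let $\rho$ be the minimum of $1$ and the distance from $z$ to the hyperplanes not passing through it. Let $\mathcal D$ be the absolute determinant of the $d$ unit normals at $z$. Each cell at $z$ contains a ball of radius $c\rho\mathcal D$. By Mecke's formula, the normals have density proportional to $\mathcal D$, and $\rho$ is independent of them with $\mathbb P(\rho<x)\le Cx$. So $(\rho\mathcal D)^{-d\delta}$ is integrable.

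Now integrate (16) in the second term of (20). We obtain
$$\gamma(\lambda)=\gamma_1(\lambda)+\gamma_2(\lambda)\,|\varsigma(\lambda)|^3,$$
with $\gamma_1,\gamma_2$ analytic and $\gamma_2(\lambda_c)=\frac23\mathfrak b_0$. By (2), $\gamma_1+\gamma_2\varsigma^3=p_d$ above $\lambda_c$, and hence identically. Below $\lambda_c$, (19) therefore gives
$$\gamma(\lambda)-p_d(\lambda)=2\gamma_2|\varsigma|^3\sim\frac{2A}{3\omega^2}(\lambda_c-\lambda)^3.\qquad∎$$
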